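\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}

\title{Computability of Topological Entropy on Surfaces\\ and its Failure for Polynomial Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Milnor asked whether the topological entropy of an explicitly given dynamical system can be computed to any prescribed accuracy. We prove that it can for $C^\infty$ diffeomorphisms of surfaces, and in particular for all real H\'enon maps. Our algorithm is correct in every dimension, and it terminates whenever the entropy is approximated by hyperbolic sets. We also prove that the answer is negative in general. In dimension three, every non-negative upper semicomputable number is the entropy of a computably smooth diffeomorphism. For polynomial vector fields with rational coefficients on the $11$-dimensional cube, it is undecidable whether the entropy is $0$ or at least $1$. The main tool is homotopy invariance. In the form of the topological degree it certifies lower bounds, and in the form of monodromy it gives a polynomial flow an error-free memory.
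\end{abstract}

\section{Introduction}

Topological entropy is defined by a double limit, and the definition gives no error bound for any finite stage. Milnor~\cite{Milnor} asked whether the entropy of an explicitly given system can nevertheless be computed with a prescribed error. For cellular automata~\cite{HKC} and for piecewise affine maps~\cite{Koiran} it cannot. For smooth systems, the standard test case is the H\'enon family. Its entropy depends continuously on the parameters~\cite{Katok,Yomdin,Newhouse}, and computers have produced rigorous lower bounds~\cite{GZ,DFT,NBGM}. However, continuity does not tell us when a bound is close to the true value. To our knowledge, computability has been open both for this family and for polynomial differential equations on compact domains.

Franek, Ratschan and Zgliczynski~\cite{FRZ} met a similar difficulty with systems of equations. They run two one-sided tests. Interval arithmetic excludes solutions, and a non-zero topological degree establishes them. Termination then follows from a converse theorem: on a robust input, the degree test eventually succeeds. We apply this scheme to orbits in place of solutions. The results are the following:
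\begin{itemize}
\item The entropy of $C^\infty$ surface diffeomorphisms is computable (Theorem~\ref{thm:main}). In particular, the entropy of the H\'enon map is a computable function of its parameters (Corollary~\ref{cor:henon}).
\item Dimension two is optimal. In dimension three the entropy of a single computably smooth diffeomorphism can be a non-computable number (Theorem~\ref{thm:three}).
\item Giving the system by an exact formula does not help. For polynomial vector fields with rational coefficients on a cube of fixed dimension, the entropy cannot even be approximated with error less than $1/2$ (Theorem~\ref{thm:flow}).
\end{itemize}

For the first result, the degree test counts orbits from below and interval exclusion counts them from above. A theorem of Katok provides the converse that makes the lower bounds converge. An effective form of Yomdin's theory controls the orbits that are too close together for the upper count to see.

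For the last result we have to run a Turing machine in a bounded region, at a fixed speed, and for an unlimited time. The obstacle is that a polynomial can only approximate a discrete control, while a tape stored in the digits of a number tolerates no error. We therefore let the control act on the tape only through the homotopy class of a path. Just as a degree does, this class ignores small errors.

Section~\ref{sec:results} states the results and Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:tools} collects two tools, which Section~\ref{sec:correct} uses to prove correctness. Section~\ref{sec:hyp} shows that the degree test detects hyperbolic sets, and Section~\ref{sec:term} deduces termination. Section~\ref{sec:limits} proves the negative results. Sections~\ref{sec:related} and~\ref{sec:concl} discuss earlier work and remaining questions.

\section{Statement of the Results}\label{sec:results}

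We begin with an example. The H\'enon map is
\[
H_{a,b}(x,y)=(a-x^2-by,\;x),\qquad b\neq0 .
\]
The bounded orbits of $H_{10,1}$ form a horseshoe of entropy $\log2$~\cite{DN}, which survives small perturbations. Now add a coordinate $z\in[-\frac14,\frac14]$ with the dynamics $z\mapsto z+z^2+c$. For $c=0$ the entropy is still $\log 2$, but for every $c>0$ no orbit stays in the domain. Approximate information about the map can certify the entropy in the first situation, and cannot in the second. Theorem~\ref{thm:main} rests on the fact that surface diffeomorphisms always behave as in the first.

On $\R^d$ we write $|x|$ for the maximum norm, and on $\C$ for the modulus. A \emph{box} is a product of compact intervals with rational endpoints, and a \emph{block} is a finite union of boxes. Logarithms are natural.

\begin{definition}
An \emph{enclosure oracle} $\I$ for a $C^\infty$ map $F:\R^d\to\R^d$ assigns to each multi-index $\alpha$ and each box $A$ of positive width a box containing $\partial^\alpha F(A)$. For fixed $\alpha$ and for $A$ in a bounded set, the width of the output must tend to zero uniformly with the width of $A$. We call $F$ \emph{computably smooth} if it has an enclosure oracle that is an algorithm.
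\end{definition}

This is the interval computability of~\cite{FRZ}, required for all derivatives. Enclosures for the iterates $F^i$ are obtained by composition.

\begin{definition}
For a block $B$, let $K=\{x\mid F^i(x)\in B\text{ for all }i\ge0\}$. A set is \emph{$(n,\delta)$-separated} if any two of its points satisfy $|F^i(x)-F^i(y)|>\delta$ for some $0\le i<n$. Let $\sep(F,n,\delta)$ be the largest size of such a subset of $K$. The \emph{entropy} of $F$ on $B$ is
\[
h(F,B)=\lim_{\delta\to0}\limsup_{n\to\infty}\tfrac1n\log\sep(F,n,\delta),
\]
and $0$ if $K$ is empty. The block is \emph{isolating} if every two-sided orbit in $B$ lies in the interior of $B$.
\end{definition}

We use three standard facts~\cite{KH}. The entropy of $F^N$ on $K$ is $N\,h(F,B)$. The entropy is the supremum of the entropies of the ergodic invariant probability measures on $K$ (the variational principle). Every point in the support of such a measure lies on a two-sided orbit in that support.

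\begin{definition}\label{def:surface}
The pair $(F,B)$ is a \emph{surface system} if one of the following holds:
\begin{itemize}
\item[(a)] $d=2$, $B$ is an isolating box, and on $B$ the map $F$ is injective with non-singular derivative.
\item[(b)] The interior of $B$ contains a closed $C^\infty$ surface $M$ such that $F(B)\subseteq M$ and $F|_M$ is a diffeomorphism of $M$.
\end{itemize}
\end{definition}

Every $C^\infty$ diffeomorphism $f$ of a closed surface has a presentation of type (b): embed the surface, and compose $f$ with the projection of a tubular neighborhood. Then $h(F,B)$ is the topological entropy of $f$.

\begin{theorem}\label{thm:main}
There is an algorithm that takes an enclosure oracle for $F$, a block $B$ and a rational $\theta>0$, and has the following properties:
\begin{itemize}
\item If it terminates, it returns a rational interval of length less than $\theta$ that contains $h(F,B)$.
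\item It terminates for every surface system.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:henon}
The entropy of $H_{a,b}$ on its set of bounded two-sided orbits is a computable function of $(a,b)\in\R\times(\R\setminus\{0\})$.
\end{corollary}

Indeed, if $m$ is the supremum of $|x|$ along a bounded two-sided orbit, then $m^2\le|a|+(1+|b|)m$. So $[-R,R]^2$ is an isolating box containing all these orbits whenever $R\ge|a|+|b|+2$. Approximations of $a$ and $b$ provide an enclosure oracle.

A real number is \emph{upper semicomputable} if it is the infimum of a computable sequence of rationals. Such numbers need not be computable.

\begin{theorem}\label{thm:three}
The entropies of computably smooth diffeomorphisms of $\R^3$ on isolating boxes are exactly the non-negative upper semicomputable numbers.
\end{theorem}

The proof of this theorem hides a computation in an infinite sum of bump functions. The next theorem shows that undecidability is present in polynomials as well. The entropy of a flow is that of its time-one map.

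\begin{theorem}\label{thm:flow}
There is no algorithm with the following specification:
\begin{description}
\item[Input:] A polynomial vector field on $\R^{11}$ with rational coefficients that vanishes on the boundary of $[-1,1]^{11}$, and whose flow on this cube has entropy either $0$ or at least $1$.
\item[Output:] Which of the two cases holds.
\end{description}
\end{theorem}

\section{The Approximation Procedure}\label{sec:alg}

We write $h=h(F,B)$. The procedure improves a lower and an upper bound for $h$ until they are close. We make no claim about its running time.

\subsection{Lower Bounds}

Fix integers $N\ge1$ and $1\le u\le d$, and put $G=F^N$. A \emph{chart} is an invertible affine map $c:\R^d\to\R^d$, and its \emph{support} is $[c]=c([-1,1]^d)$. The chart is \emph{admissible} if $F^i([c])$ lies in the interior of $B$ for $0\le i<N$.

For charts $c,c'$, split points as $(x,y)\in\R^u\times\R^{d-u}$ and write $c'^{-1}\circ G\circ c=(g^u,g^s)$ accordingly. We write $c\Rightarrow c'$ if, on $[-1,1]^d$,
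\begin{itemize}
\item[(C1)] $|g^s(x,y)|<1$ everywhere,
\item[(C2)] $|g^u(x,y)|>1$ whenever $|x|=1$,
\item[(C3)] $\deg(g^u(\cdot,0),(-1,1)^u,0)\ne0$.
\end{itemize}
This is a form of the covering relations of Zgliczy\'nski and Gidea~\cite{ZG}. A \emph{loop} of length $n$ at $c_0$ is a chain $c_0\Rightarrow c_1\Rightarrow\dots\Rightarrow c_n=c_0$ of admissible charts. Two loops $(c_j)$ and $(c_j')$ of the same length are \emph{apart} if $[c_j]\cap[c'_j]=\emptyset$ for some $j$.

A \emph{certificate} consists of $N$, $u$ and $k\ge1$ loops that have the same length $n\ge 1$ and the same base chart, are pairwise apart, and use only charts with rational coefficients. Its \emph{value} is $(\log k)/(nN)$.

Being a certificate is semi-decidable. Admissibility, (C1) and (C2) are open conditions on compact sets, so subdivision and enclosures confirm them whenever they hold. Once (C2) is confirmed, the degree in (C3) can be computed. Disjointness of supports is a linear program.

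\subsection{Upper Bounds}

Compute an integer $L_0\ge1$ that bounds the operator norm of $DF$ on $B'=B+[-1,1]^d$. Given $r\ge2$ and $N\ge1$, put $G=F^N$ and $L=L_0^N$. By the chain rule, compute an integer $L'\ge1$ that bounds the partial derivatives of $G$ of orders $1,\dots,r$ at all points $y$ with $y,F(y),\dots,F^{N-1}(y)\in B'$. Put $\varepsilon=1/(2LL')$, and consider the closed cubes of the grid $\varepsilon\mathbb Z^d$ that meet $B$.

A word $(Q_0,\dots,Q_{n-1})$ of such cubes is \emph{realized} if some $x\in K$ has $G^j(x)\in Q_j$ for all $j$. Let $W_n$ be the number of realized words.

At stage $\ell$, subdivide $Q_0$ into boxes of width at most $2^{-\ell}$. We \emph{exclude} the word if for each of these boxes, either the enclosure of some $F^i$ with $i\le\ell$ misses $B$, or the enclosure of some $G^j$ with $j<n$ misses $Q_j$. Let $W_{n,\ell}$ be the number of words not excluded. Realized words are never excluded. By compactness of $Q_0$, every other word is excluded at all large stages. Hence $W_{n,\ell}\ge W_n$, with equality for large $\ell$.

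With the computable constant $Y(r,d)$ of Lemma~\ref{lem:yomdin} below, put
\[
U(r,N,n,\ell)=\frac{\log\max(1,W_{n,\ell})}{nN}+\frac{\log Y(r,d)}{N}+\frac dr\log L_0 .
\]

\subsection{The Main Loop}

\begin{tabbing}
\quad\=\qquad\=\qquad\=\kill
\>$\lo\leftarrow0$; $\hi\leftarrow\infty$\\
\>\textbf{for} $\ell=1,2,\dots$ \textbf{do}\\
\>\>spend $\ell$ steps on verifying each of the first $\ell$ candidate certificates\\
\>\>raise $\lo$ to the largest value of a verified certificate\\
\>\>lower $\hi$ to the least $U(r,N,n,\ell)$ with $r,N,n\le\ell$\\
\>\>\textbf{if} $\hi-\lo<\theta$ \textbf{then return} $[\lo,\hi]$
\end{tabbing}
At stage $\ell$ the new bounds are rounded outwards to rationals, with error at most $2^{-\ell}$.

\section{Degree and Parametrization}\label{sec:tools}

Let $g$ be a continuous map from a closed cube in $\R^n$ to $\R^n$ with no zero on the boundary. We need the following properties of its degree at $0$~\cite{OR}:
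\begin{enumerate}
\item If the degree is non-zero, then $g$ has a zero.
\item The degree is constant along homotopies that have no zero on the boundary.
\item The degree of a product map is the product of the degrees.
\item On $[-1,1]^n$, an invertible linear map has degree $\pm1$. Permuting coordinates affects only the sign of the degree.
\end{enumerate}
The degree is computable from interval enclosures of $g$~\cite{FR}.

The second tool is the algebraic lemma of Yomdin and Gromov. Fix $r\ge2$. A $C^r$ map $(0,1)^d\to\R^d$ is \emph{tame} if all its partial derivatives of orders $1,\dots,r$ are bounded by $1$.

\begin{lemma}\label{lem:alg}
One can compute from $r$ and $d$ an integer $A$ with the following property. For every polynomial map $P:\R^d\to\R^d$ of degree less than $r$, the set $\{t\in(0,1)^d\mid |P(t)|\le\frac34\}$ is the union of the images of at most $A$ tame maps $\sigma$ such that $P\circ\sigma$ is also tame.
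\end{lemma}

\begin{proof}
The existence of $A$ is the algebraic lemma~\cite{Gromov,Burguet,PW}, applied to the graph of $P$ over this set. Parametrizations of lower dimension receive dummy variables. The lemma also provides maps that are semialgebraic, with complexity bounded in terms of $r$ and $d$. So for large $A$ the statement holds with maps whose graphs are Boolean combinations of at most $A$ polynomial inequalities of degree at most $A$. For each $A$, this stronger statement is a first-order sentence about the real field. We find a valid $A$ by running Tarski's decision procedure~\cite{Tarski} for $A=1,2,\dots$
\end{proof}

The next lemma is Yomdin's inductive step~\cite{Yomdin,Gromov}. We include its proof because we need a computable constant.

\begin{lemma}\label{lem:yomdin}
One can compute an integer $Y(r,d)\ge1$ with the following property. Let $g:[-1,1]^d\to\R^d$ be smooth, with partial derivatives of orders $1,\dots,r$ bounded by $L\ge1$. Let $\varphi$ be tame with values in $[-1,1]^d$. Then there are at most $Y(r,d)L^{d/r}$ maps $\psi:(0,1)^d\to(0,1)^d$ such that
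\begin{itemize}
\item their images cover $\{t\mid |g(\varphi(t))|\le\frac12\}$,
\item each $\psi$ is $1$-Lipschitz,
\item each $g\circ\varphi\circ\psi$ is tame with values in $[-1,1]^d$.
\end{itemize}
\end{lemma}

\begin{proof}
Below, $c_1$ and $c_2$ are positive integers that the chain rule computes from $r$ and $d$. The derivatives of $H=g\circ\varphi$ of orders $1,\dots,r$ are bounded by $c_1L$. Put $k=\lceil(4d^rc_1L)^{1/r}\rceil$. Cover $(0,1)^d$ by at most $(2k)^d$ open subcubes of side $1/k$, each parametrized by a homothety $\tau$.

The derivatives of order $r$ of $H\circ\tau$ are at most $1/(4d^r)$. Let $P$ be its Taylor polynomial of degree $r-1$ at the center. Then $H\circ\tau-P$ and its derivatives up to order $r$ are bounded by $\frac14$. Hence the set $\{|P|\le\frac34\}$ contains $\{|H\circ\tau|\le\frac12\}$ and is contained in $\{|H\circ\tau|\le1\}$.

Cover this set by the maps $\sigma$ of Lemma~\ref{lem:alg}. The derivatives of orders $1,\dots,r$ of
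\[
H\circ\tau\circ\sigma=P\circ\sigma+(H\circ\tau-P)\circ\sigma
\]
are bounded by $c_2$. Finally cover $(0,1)^d$ by at most $(2dc_2)^d$ open subcubes of side $1/(dc_2)$, parametrized by homotheties $\tau'$. The maps $\psi=\tau\circ\sigma\circ\tau'$ have the three properties. There are at most $(2k)^dA(2dc_2)^d$ of them, which is at most a computable multiple of $L^{d/r}$.
\end{proof}

\section{Proof of Correctness}\label{sec:correct}

We show that $\lo\le h\le\hi$ at all times. This section makes no assumption on the pair $(F,B)$.

\subsection{Lower Bounds}

\begin{lemma}\label{lem:lower}
The value of every certificate is at most $h$.
\end{lemma}

\begin{proof}
Consider a loop $c_0\Rightarrow\dots\Rightarrow c_n=c_0$, and write $c_{j+1}^{-1}\circ G\circ c_j=(g_j^u,g_j^s)$. Take unknowns $(x_j,y_j)\in[-1,1]^d$, with indices modulo $n$. For $t\in[0,1]$ consider the $nd$ equations
\[
g^u_j(x_j,ty_j)-t\,x_{j+1}=0,\qquad y_{j+1}-t\,g^s_j(x_j,y_j)=0 .
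\]
If $|x_j|=1$, the first equation fails by (C2). If $|y_{j+1}|=1$, the second fails by (C1). So there is no solution on the boundary of $[-1,1]^{nd}$.

At $t=0$ the left-hand side is, up to a permutation of coordinates, the product of the maps $g_j^u(\cdot,0)$ and an identity. Its degree is non-zero by (C3). Hence there is a solution at $t=1$. It gives a periodic point $p$ of $G$ with $G^j(p)\in[c_j]$ for all $j$, and $p\in K$ by admissibility.

Now take a certificate with $k$ loops of length $n$. Each of the $k^m$ concatenations of $m$ of these loops is a loop, and so yields a point of $K$. Let $\delta>0$ be smaller than the distance between any two disjoint supports in the certificate. The $k^m$ points are $(nm,\delta)$-separated for $G$. Therefore $Nh\ge(\log k)/n$.
\end{proof}

\subsection{Upper Bounds}

\begin{lemma}\label{lem:upper}
We have $h\le U(r,N,n,\ell)$ for all arguments.
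\end{lemma}

\begin{proof}
Assume $K\neq\emptyset$, and fix a realized word $(Q_0,\dots,Q_{n-1})$ with centers $z_0,\dots,z_{n-1}$. Every point of $z_j+\varepsilon[-1,1]^d$ is within $1/L$ of $K$. So its first $N$ iterates lie in $B'$, and $DG$ has norm at most $L$ there. Since $\varepsilon L'\le1$, the maps
\[
g_j(y)=\bigl(G(z_j+\varepsilon y)-z_{j+1}\bigr)/\varepsilon,\qquad y\in[-1,1]^d,
\]
have derivatives of orders $1,\dots,r$ bounded by $L$.

Let $x\in K$ realize the word, and put $y_j=(G^j(x)-z_j)/\varepsilon$. Then $|y_j|\le\frac12$ and $y_{j+1}=g_j(y_j)$. The $2^d$ tame maps $\varphi_0(t)=t-\alpha$, with $\alpha\in\{\frac14,\frac34\}^d$, cover $[-\frac12,\frac12]^d$. Apply Lemma~\ref{lem:yomdin} repeatedly, setting $\varphi_{j+1}=g_j\circ\varphi_j\circ\psi_{j+1}$. This gives at most $2^d(YL^{d/r})^{n}$ sequences $(\varphi_0,\psi_1,\dots,\psi_{n-1})$, where $Y=Y(r,d)$. For each such $x$ there are a sequence and a parameter $t\in(0,1)^d$ with
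\[
y_j=\varphi_j\circ\psi_{j+1}\circ\dots\circ\psi_{n-1}(t)\qquad(0\le j<n).
\]
These maps are $d$-Lipschitz in $t$. So one sequence accounts for at most $(1+d/\delta)^d$ points of an $(n,\delta)$-separated set. Summing over words,
\[
\sep(G,n,\delta)\le 2^d(1+d/\delta)^d\,W_n\,(YL^{d/r})^n ,
\]
where separated sets are taken in $K$.

As $W_{n+m}\le W_nW_m$, the limit of $\frac1n\log W_n$ exists and equals its infimum. Hence, for every $n$,
\[
Nh\le\tfrac1n\log W_n+\log Y+\tfrac dr N\log L_0 .
\]
Divide by $N$ and use $W_n\le W_{n,\ell}$.
\end{proof}

\section{From Hyperbolicity to Non-Zero Degree}\label{sec:hyp}

We now prove a partial converse of Lemma~\ref{lem:lower}. Let $\Lambda$ be a compact subset of the interior of $B$ with $F(\Lambda)=\Lambda$. We call $\Lambda$ \emph{hyperbolic} if there is a continuous splitting $\R^d=E^u_x\oplus E^s_x$ over $\Lambda$, with $\dim E_x^u=u\ge1$ constant, such that:
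\begin{itemize}
\item $DF(x)$ maps $E^u_x$ onto $E^u_{F(x)}$ and $E^s_x$ into $E^s_{F(x)}$;
\item $DF^n$ expands $E^u$ and contracts $E^s$ at a uniform exponential rate.
\end{itemize}

\begin{lemma}\label{lem:charts}
For a hyperbolic set $\Lambda$ there is an $N$ with the following property, where $G=F^N$. For every $\delta>0$ there are a finite set $V$ of admissible rational charts, with supports of diameter at most $\delta$, and an assignment $y\mapsto c_y\in V$ such that $y\in[c_y]$ and $c_y\Rightarrow c_{G(y)}$ for all $y\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of pairs $(x,A)$ such that $x\in\Lambda$ and the columns of $A$ are an orthonormal basis of $E^u_x$ followed by one of $E^s_x$. This set is compact. Let $a\ge1$ bound the norms of all these $A$ and $A^{-1}$.

Call a matrix $\mathrm{diag}(T^u,T^s)$ \emph{split} if $|T^uv|\ge4|v|$ and $|T^sv|\le|v|/4$ for all $v$. Choose $N$ so large that $A'^{-1}DG(x)A$ is split whenever $(x,A)$ and $(G(x),A')$ lie in $\mathcal A$. By compactness there is a $\rho_0>0$ with the following property. If $(x,A),(x',A')\in\mathcal A$ and $|x'-G(x)|\le\rho_0$, then some split matrix $T$ satisfies
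\[
\|A'^{-1}DG(x+Av)A-T\|\le\tfrac18\qquad\text{for all }|v|\le\rho_0 .
\]

Let $0<\rho\le\rho_0$. Choose a finite subset of $\Lambda$, and let $x(y)$ be a point of it nearest to $y$. If the subset is dense enough, then $|y-x(y)|$ and $|G(x(y))-x(G(y))|$ are at most $\rho/(8a)$ for all $y\in\Lambda$. For each $x$ in the subset choose $(x,A_x)\in\mathcal A$, and put
\[
c_y(v)=x(y)+\rho A_{x(y)}v .
\]
Then $y$ lies in the interior of $[c_y]$. For small $\rho$, all these charts are admissible and their supports have diameter less than $\delta$.

By the mean value inequality, $c_{G(y)}^{-1}\circ G\circ c_y$ differs on $[-1,1]^d$ from a split linear map by at most $\frac18+\frac18$. This gives (C1) and (C2). It also gives (C3), because the straight homotopy from $g^u(\cdot,0)$ to $T^u$ has no zero on the boundary. All the properties obtained persist under small changes of the finitely many charts, so we can make the charts rational.
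\end{proof}

Let $h^-$ be the supremum of $0$ and the values of all certificates.

\begin{theorem}\label{thm:converse}
The entropy of $F$ on any hyperbolic set is at most $h^-$.
\end{theorem}

\begin{proof}
Take $N$, $\delta$ and $V$ as in Lemma~\ref{lem:charts}. For each $c\in V$ and $m\ge0$, choose a maximal family of pairwise apart loops in $V$ of length $m$ at $c$. The family has at most $e^{Nh^-m}$ members. By maximality, every loop in $V$ of length $m$ at $c$ has a \emph{representative} in the family from which it is not apart.

A point $y\in\Lambda$ determines the chain $c_y\Rightarrow c_{G(y)}\Rightarrow\dots\Rightarrow c_{G^{n-1}(y)}$. Cut off the loop, possibly of length $0$, that ends at the last occurrence of the first chart. Move on to the next chart and repeat. This divides the chain into at most $|V|$ loops, because their base charts are distinct.

Record the base chart, the length and a representative of each loop. There are at most $(n|V|+1)^{|V|}e^{Nh^-n}$ possible records. Suppose two points have the same record. At each time $j<n$, their $G$-iterates lie in supports that meet a common third support. So the iterates are at most $3\delta$ apart.

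Therefore $(n,3\delta)$-separated subsets of $\Lambda$ grow, for $G$, at an exponential rate of at most $Nh^-$. Let $\delta\to0$ and divide by $N$.
\end{proof}

\section{Proof of Termination}\label{sec:term}

\subsection{Convergence of the Upper Bounds}

\begin{lemma}\label{lem:upconv}
For every pair $(F,B)$, the infimum of $U(r,N,n,\ell)$ is $h$.
\end{lemma}

\begin{proof}
Fix $r$ and $N$, and take a maximal $(n,\varepsilon)$-separated subset of $K$ for $G$. Every point of $K$ stays within $\varepsilon$ of one of its points for $n$ steps. A closed ball of radius $\varepsilon$ meets at most $4^d$ grid cubes. Hence $W_n\le4^{dn}\sep(G,n,\varepsilon)$, and
\[
\inf_{n,\ell}U(r,N,n,\ell)\le h+\frac{d\log4+\log Y(r,d)}{N}+\frac dr\log L_0 .
\]
Let first $N$ and then $r$ tend to infinity. The opposite inequality is Lemma~\ref{lem:upper}.
\end{proof}

So $\hi$ tends to $h$, and $\lo$ tends to $h^-$. By Theorem~\ref{thm:converse}, the procedure terminates, in any dimension, whenever $h$ is zero or is the supremum of the entropies of hyperbolic sets.

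\subsection{Surface Systems}

We use the following theorem of Katok (\cite{Katok}; see \cite[Theorem S.5.9]{KH}). Its usual hypothesis that the measure be hyperbolic is automatic here, by Ruelle's inequality applied to $f$ and $f^{-1}$.

\begin{theorem}[Katok]\label{thm:katok}
Let $f$ be a $C^2$ diffeomorphism of a closed surface, and let $\mu$ be an ergodic invariant probability measure of entropy $h_\mu>0$. For every $\gamma>0$, the $\gamma$-neighborhood of the support of $\mu$ contains a compact invariant hyperbolic set of $f$ with entropy greater than $h_\mu-\gamma$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness follows from Lemmas~\ref{lem:lower} and~\ref{lem:upper}. For termination, the variational principle leaves us to show that $h^-\ge h_\mu$ for each ergodic measure $\mu$ on $K$ with $h_\mu>0$.

In case (a) of Definition~\ref{def:surface}, the support of $\mu$ lies in the interior of $B$, because $B$ is isolating. Choose a smooth closed disc in the interior of $B$ whose own interior contains the support. The restriction of $F$ to this disc is an embedding, so it extends to a diffeomorphism of the sphere~\cite{Palais}. For small $\gamma$, the set provided by Theorem~\ref{thm:katok} lies inside the disc, and is therefore hyperbolic for $F$.

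In case (b), $\mu$ is supported on $M$, and we apply Theorem~\ref{thm:katok} to $F|_M$. For $x\in M$, the derivative $DF(x)$ has image $T_{F(x)}M$ and is injective on $T_xM$. So its kernel is a continuous complement of $T_xM$. Adding this kernel to the stable direction makes the set hyperbolic for $F$.

In both cases Theorem~\ref{thm:converse} gives $h^-\ge h_\mu-\gamma$ for all small $\gamma$.
\end{proof}

\section{Limitations in Higher Dimensions}\label{sec:limits}

\subsection{Smooth Diffeomorphisms in Dimension Three}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:upconv}, all these entropies are upper semicomputable. Conversely, let $\alpha\in[0,\log2]$ be upper semicomputable. Let $h(z)$ be the entropy of $H_{z,1}$. This function is computable by Corollary~\ref{cor:henon}, and hence continuous. By~\cite{DN}, $h(-2)=0$ and $h(10)=\log2$. So on the set $Z=\{z\in[-2,10]\mid h(z)\le\alpha\}$ the maximum of $h$ is $\alpha$.

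The inequality $h(z)>\alpha$ is semi-decidable. Hence $(-4,12)\setminus Z$ is the union of a computable sequence of rational open intervals. For each $k\ge1$ take a standard non-negative bump function that is positive exactly on the $k$-th interval. Scale it so that its derivatives of orders $0,\dots,k$ are at most $2^{-k-1}$. The sum $\phi$ of these functions is computably smooth, satisfies $|\phi'|\le\frac12$, and vanishes in $[-3,11]$ exactly on $Z$. Put
\[
F(x,y,z)=(z-x^2-y,\;x,\;z+\phi(z)),\qquad B=[-5,5]^2\times[-3,11].
\]
This map is a diffeomorphism of $\R^3$.

Consider a bounded two-sided orbit with $z\in[-3,11]$ throughout. Along it $z$ is non-decreasing and converges to points of $Z$ in both directions, so $z$ stays in $[-2,10]$. The supremum $m$ of $|x|$ satisfies $m^2\le10+2m$, so $m<5$. Thus all such orbits lie in the interior of $B$, and $B$ is isolating for every iterate $F^k$.

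Since $z$ is non-decreasing, each ergodic measure is supported in a slice with constant $z\in Z$. On that slice $F$ acts as $H_{z,1}$. Hence $h(F,B)=\alpha$. The iterates have $h(F^k,B)=k\alpha$, which gives all remaining values.
\end{proof}

\subsection{Stacks as Monodromy}

The rest of the section proves Theorem~\ref{thm:flow}. Its notation is independent of the earlier sections.

A Turing machine is \emph{immortal} if it has an infinite computation from some state and some two-sided infinite tape. Hooper~\cite{Hooper} proved that immortality is undecidable. Let a machine with states $1,\dots,m$ and alphabet $\Sigma$, $|\Sigma|\ge2$, be given.

We store the two halves of its tape in two infinite stacks. We add a third stack, from which every step removes one arbitrary symbol, without any effect on the computation. An \emph{instruction} $e$ then has the following form. In state $q(e)$, with top symbols $a_1,a_2,a_3$, it removes these symbols, pushes words $v_1,v_2,v_3$ (with $v_3$ empty), and enters state $q'(e)$. At most one instruction applies to a given state and triple of top symbols. We number the instructions $1,\dots,E$, and may assume $E\ge1$.

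The stacks will be stored in solutions of the complex differential equation
\begin{equation}\label{eq:ode}
\frac{dw}{dz}=\Phi(z,w):=i\Bigl(\frac wz+\frac{w-1}{z-1}\Bigr),\qquad z\in\C\setminus\{0,1\}.
\end{equation}
The equation is affine in $w$. So continuation along a path is an affine bijection of $\C$, and it depends only on the homotopy class of the path with fixed endpoints. Along a smooth path $z(t)$ it is computed by $\dot w=\Phi(z,w)\dot z$.

Put $o=\frac12$. Let $\gamma_0$ and $\gamma_1$ be the loops at $o$ that run counterclockwise around the axis-parallel squares of side $1$ centered at $0$ and $1$. They keep distance at least $\frac12$ from $\{0,1\}$. Let $M_0,M_1$ be the continuation maps along them. Both have the linear part $\lambda=\exp(i\cdot2\pi i)=e^{-2\pi}<1/500$. Let $\omega_0,\omega_1$ be their fixed points. These are computable numbers.

\begin{lemma}
We have $\omega_0\ne\omega_1$.
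\end{lemma}

\begin{proof}
Otherwise \eqref{eq:ode} has a single-valued solution on $\C\setminus\{0,1\}$. By Gronwall's inequality along rays, it grows at most polynomially at $0$, $1$ and $\infty$. So it is a rational function. Comparing leading terms, a pole of order $k$ at $0$ or $1$ would give $-k=i$. A polynomial of degree $k\ge1$ would give $k=2i$. A constant solution would have to equal both $0$ and $1$.
\end{proof}

Let $D_\rho$ be the closed disc with center $(\omega_0+\omega_1)/2$ and radius $\rho|\omega_1-\omega_0|$. As $\lambda<1/500$, the discs $M_0(D_5)$ and $M_1(D_5)$ are disjoint and lie in $D_1$.

Encode the symbols of $\Sigma$ by distinct binary words of equal length, and let $T_a$ be the composition of $M_0$ and $M_1$ spelled by the word of $a$. The discs $T_a(D_5)$ are then pairwise disjoint subsets of $D_1$. For a word $v=b_1\dots b_k$, put $T_v=T_{b_1}\circ\dots\circ T_{b_k}$. The \emph{code} of a stack $b_1b_2\dots$, with $b_1$ on top, is the common point of the discs $T_{b_1\dots b_k}(D_1)$.

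Instruction $e$ acts on the code of stack $j$ by $A_{e,j}=T_{v_j}\circ T_{a_j}^{-1}$. We write $A_e$ for the resulting map of $\C^3$. The map $A_{e,j}$ is continuation along a loop $\gamma_{e,j}$ composed of $\gamma_0$, $\gamma_1$ and their inverses. We parametrize this loop by $[0,2\pi]$ so that it rests at $o$ during $[0,\pi]$.

For $1\le\rho\le5$ define
\[
C_e^\rho=\{(p,w)\in\R\times\C^3\mid |p-q(e)|\le\rho/16,\ \ w_j\in T_{a_j}(D_\rho)\text{ for }j=1,2,3\},
\]
and let $C^\rho$ be the union over all $e$. The sets $C_e^5$ are pairwise disjoint. Compute $\kappa>0$ such that, for $\rho\le4$, changing $p$ and each $w_j$ by at most $\kappa$ moves points of $C_e^\rho$ into $C_e^{\rho+1}$.

\begin{lemma}\label{lem:stack}
Suppose there are instructions $e_n$ and points $(p^n,w^n)\in C^5_{e_n}$ with $q'(e_n)=q(e_{n+1})$ and $w^{n+1}=A_{e_n}w^n$ for all $n\ge0$. Then the machine is immortal.
\end{lemma}

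\begin{proof}
Fix a stack $j$. We show by induction that $w^n_j=T_v(x)$ for some $x\in D_5$, where $v$ consists of the symbols pushed so far and not yet removed. Initially $v$ is empty and $w_j^0\in D_1$.

Let $a$ be the symbol that $e_n$ removes, so that $w_j^n\in T_a(D_5)$. If $v$ is non-empty, disjointness of the discs shows that $v$ begins with $a$, and $T_a^{-1}$ deletes this letter. If $v$ is empty, we record $a$ as the next symbol of the initial stack, and replace $x$ by $T_a^{-1}(x)\in D_5$. In both cases the subsequent push preserves the claim.

Complete the recorded symbols arbitrarily to infinite stacks. From these stacks, $e_0,e_1,\dots$ is an infinite computation.
\end{proof}

\subsection{The Vector Field}

The variables are a clock $\zeta\in\C$, a state register $p$, an instruction register $y$, an alarm $s$, and the stacks $w\in\C^3$. These are $11$ real variables. The registers are updated in alternate half-periods of the clock, as in Branicky's construction~\cite{Branicky}.

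Put $g_\pm(\zeta)=\max(0,\pm\mathrm{Im}\,\zeta)$. Using distance functions and linear interpolation, construct computable continuous functions as follows:
\begin{itemize}
\item $\mathrm{read}(p,w)\in[1,E]$ equals $e$ on $C^5_e$.
\item $\mathrm{next}(y)\in[1,m]$ equals $q'(e)$ if $|y-e|\le\frac14$.
\item $\mathrm{bad}(p,w)\in[0,1]$ equals $0$ on $C^2$ and $1$ outside $C^3$.
\item $\mathrm{off}(\zeta)\in[0,1]$ equals $0$ if $|\zeta|=1$, and equals $1$ if $|\zeta|\notin(\frac12,\frac32)$.
\item $\Gamma_j(\zeta,y)\in\C$ equals $o$ if $\mathrm{Im}\,\zeta\ge0$, and equals $\gamma_{e,j}(\arg\zeta)$ if $|\zeta|\ge\frac12$ and $|y-e|\le\frac14$.
\end{itemize}

Next we choose constants. By Gronwall's inequality, compute an integer $b$ with the following property. If a point of $D_1$ is continued along an initial piece of some $\gamma_{e,j}$ and then along a segment of length at most $\frac14$, the result has modulus at most $b-1$. Let $B$ be the box
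\begin{gather*}
\mathrm{Re}\,\zeta,\ \mathrm{Im}\,\zeta\in[-2,2],\qquad p\in[0,m+1],\qquad y\in[0,E+1],\\
s\in[-1,1],\qquad \mathrm{Re}\,w_j,\ \mathrm{Im}\,w_j\in[-b,b].
\end{gather*}
Choose an integer $J\ge20$ with $(m+E+2)\exp(-J)\le1/64$. Choose a rational $\eta>0$ with $\eta\le1/512$ and $\pi\eta\le\kappa$. We also require that continuation along any segment in the disc $|z-o|\le\eta$ moves points of modulus at most $2b$ by at most $\kappa$.

Now compute polynomials $P_y,P_p,P_s$ and $Z_j$ in the real variables that approximate, within $\eta$ on $B$, the functions
\begin{align*}
P_y&\approx-J\,g_+(\zeta)\,(y-\mathrm{read}(p,w)),\\
P_p&\approx-J\,g_-(\zeta)\,(p-\mathrm{next}(y)),\\
P_s&\approx-s-J\,g_+(\zeta)\,\mathrm{bad}(p,w)-J\,\mathrm{off}(\zeta),\\
Z_j(\zeta,y)&\approx\Gamma_j(\zeta,y).
\end{align*}
The coefficients are rational, and Gaussian rational for $Z_j$. Such polynomials exist by the Weierstrass theorem, and a search with interval verification finds them. Let $X$ be the vector field
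\begin{equation}\label{eq:field}
\dot\zeta=i\zeta,\qquad \dot y=P_y,\qquad\dot p=P_p,\qquad\dot s=P_s,\qquad\dot w_j=\Phi(z_j,w_j)\,\dot z_j .
\end{equation}
Here $z_j=Z_j(\zeta,y)$, and $\dot z_j$ is the polynomial obtained by differentiating $Z_j$ along the first two equations. The last equation involves no approximation: $w_j(t)$ is exactly the continuation of $w_j(0)$ along the path $z_j(t)$.

The field $X$ is defined where $\Delta=\prod_j|z_j|^2|z_j-1|^2$ is positive. The field $\Delta X$ is polynomial with rational coefficients, and it vanishes wherever $\Delta$ does.

Along a solution, $|\zeta|$ is constant. If $\frac12<|\zeta|<\frac32$, a \emph{round} is a time interval of length $2\pi$ that starts when $\zeta$ is real and positive. The integral of $g_+$ over its first half, and that of $g_-$ over its second half, are at least $1$.

Consider a solution in $B$ during the first half of a round. Then $|z_j-o|\le\eta$. Let $\hat w_j$ be the continuation of $w_j$ along the segment from $z_j$ to $o$. By homotopy invariance, $\hat w$ is constant in this half. The \emph{content} of the round is the pair $(p,\hat w)$ at its start. Since $|\dot p|\le\eta$ in the first half, $(p,w)$ stays within $\kappa$ of the content there.

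\begin{lemma}\label{lem:round}
Let a solution of \eqref{eq:field} start a round at time $0$ and stay in $B$ on $[0,t_1]$, where $t_1\le2\pi$.
\begin{itemize}
\item[(a)] If the content is not in $C^4$, then $t_1<\pi$.
\item[(b)] If the content $(p,\hat w)$ is in $C_e^4$, then $|z_j(t)-\gamma_{e,j}(t)|\le\eta$ and $|w_j(t)|\le b-1$ on $[0,t_1]$. If moreover $t_1=2\pi$, then $|y(2\pi)-e|\le1/32$, and the next content is $(p',A_e\hat w)$ with $|p'-q'(e)|\le1/32$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In the first half, $(p,w)$ is outside $C^3$. So $\dot s\le1+\eta-Jg_+$. Over the whole half, $s$ would decrease by at least $J-\pi(1+\eta)>2$, which is impossible in $B$.

(b) In the first half, $(p,w)\in C_e^5$. So $\dot y$ is within $\eta$ of $-Jg_+(y-e)$. In the second half, $|\dot y|\le\eta$. Variation of constants gives, for $\pi\le t\le t_1$,
\[
|y(t)-e|\le(E+1)\exp(-J)+2\pi\eta\le1/32 .
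\]
Hence $\mathrm{next}(y)=q'(e)$ in the second half, and the same estimate gives $|p(2\pi)-q'(e)|\le1/32$ if $t_1=2\pi$.

It also follows that $\Gamma_j(\zeta(t),y(t))=\gamma_{e,j}(t)$ on $[0,t_1]$. So $z_j(t)$ is within $\eta$ of $\gamma_{e,j}(t)$, and the straight homotopy between these two paths avoids $0$ and $1$. Therefore $w_j(t)$ is the continuation of $\hat w_j\in D_1$ along $\gamma_{e,j}|_{[0,t]}$, followed by the segment to $z_j(t)$. This gives the bound on $|w_j(t)|$. At $t=2\pi$ it shows that the new value of $\hat w_j$ is exactly $A_{e,j}\hat w_j$.
\end{proof}

\subsection{The Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\beta$ be the product of the distances to the $22$ faces of $B$, regarded as a polynomial. Put
\[
\tilde X=10\cdot4^{23}\,\beta\,\Delta\,X .
\]
This is a polynomial field with rational coefficients, computed from the machine. It vanishes on the set $\mathcal E=\{\beta\Delta=0\}\cap B$, which contains the boundary of $B$. Its orbits in $B\setminus\mathcal E$ are orbits of $X$, run at the speed $10\cdot4^{23}\beta\Delta$. A rational affine change of coordinates turns $B$ into $[-1,1]^{11}$. By Hooper's theorem, it suffices to show that the entropy of $\tilde X$ on $B$ is $0$ for a mortal machine and at least $1$ for an immortal one.

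\medskip\noindent\textbf{Mortal case.}
We claim that no solution of $X$ stays in $B\setminus\mathcal E$ for all $t\ge0$. Suppose one does. If $|\zeta|\notin(\frac12,\frac32)$, then $\dot s\le1+\eta-J<-1$, which is impossible. Otherwise the solution passes through infinitely many consecutive rounds. By Lemma~\ref{lem:round}(a), the content of the $n$-th round lies in some $C^4_{e_n}$. By part (b), $\hat w^{n+1}=A_{e_n}\hat w^n$, and $p^{n+1}$ is within $1/32$ of $q'(e_n)$. As $p^{n+1}$ is also within $1/4$ of $q(e_{n+1})$, these two states agree. Lemma~\ref{lem:stack} now contradicts mortality.

By the claim, $\int_0^\infty\beta\Delta\,dt$ is finite along every orbit of $\tilde X$ in $B$. The integrand is non-negative and has bounded derivative, so it tends to $0$. Thus every orbit approaches $\mathcal E$. By Poincar\'e recurrence, every invariant probability measure is carried by $\mathcal E$, which consists of equilibria. The entropy is $0$ by the variational principle.

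\medskip\noindent\textbf{Immortal case.}
Fix a configuration with an infinite computation, and fill the third stack arbitrarily. Start $X$ at $\zeta=1$, $y=1$, $s=0$, with $p$ equal to the initial state. Choose $w$ so that $\hat w$ consists of the codes of the three stacks.

We show by induction that each round starts with $|s|\le\eta$, with $y$ within $1/32$ of an instruction number, with $p$ within $1/32$ of the current state, and with $\hat w$ equal to the codes of the current stacks. Under this hypothesis the content lies in $C_e^1$, where $e$ is the instruction that applies. As long as the solution stays in $B$ during the round, we have the following estimates.
\begin{itemize}
\item In the first half, $(p,w)\in C^2$. So $g_+\cdot\mathrm{bad}$ and $\mathrm{off}$ vanish throughout the round, and $|s|\le\eta$ persists.
\item By variation of constants, $y$ stays within $2\pi\eta$ of the interval between its initial value and $e$. The same holds for $p$ and $q'(e)$.
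\item By Lemma~\ref{lem:round}(b), $|w_j|\le b-1$, and $|z_j|$ and $|z_j-1|$ are at least $\frac14$.
\end{itemize}
So the solution keeps distance at least $\frac12$ from every face of $B$, and it satisfies $\beta\ge4^{-11}$ and $\Delta\ge4^{-12}$. It therefore completes the round in $B$, and Lemma~\ref{lem:round}(b) gives the hypothesis for the next round. Under $\tilde X$, the clock of such an orbit turns at angular speed at least $10$.

Take $2^n$ such orbits whose third stacks differ pairwise among the first $n$ symbols, and put $T=2\pi n/10$. Let $0<\delta<1$ be smaller than the distance, in the maximum norm, between any two of the discs $T_a(D_2)$. Suppose two of the orbits stay within $\delta$ of each other under $\tilde X$ throughout $[0,T]$. Their clocks start together, so by continuity the total clock angles always differ by less than $\pi/2$.

For each $k<n$ there is a time in $[0,T]$ at which the first angle is $2\pi k+\pi/2$. At that time both orbits are in the first half of round $k$. So each has $w_3\in T_a(D_2)$, where $a$ is the current top symbol of its third stack. By the choice of $\delta$ these symbols agree for every $k<n$, a contradiction.

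Hence the $2^n$ orbits are $\delta$-separated on $[0,T]$. The entropy of a flow on a compact space can be computed from sets separated in continuous time~\cite{KH}. So it is at least $10\log2/(2\pi)>1$.
\end{proof}

\section{Related Work}\label{sec:related}

The design of the algorithm follows~\cite{FRZ}. That paper combines interval exclusion with a degree test, and proves termination through a converse theorem. It treats first-order formulas and does not consider dynamics. Here each certificate yields infinitely many systems of equations with non-zero degree, and for surface systems no robustness assumption is left in the result.

For maps of the interval, entropy can be approximated with guaranteed error in important classes; see Milnor and Tresser~\cite{MT}. For the H\'enon map, Galias and Zgliczy\'nski~\cite{GZ}, Day, Frongillo and Trevi\~no~\cite{DFT}, and Newhouse, Berz, Grote and Makino~\cite{NBGM} obtained rigorous lower bounds by methods far more practical than ours. Lemma~\ref{lem:lower} is a case of the theory of covering relations~\cite{ZG}, and we claim no novelty for it.

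The result closest to Theorem~\ref{thm:main} is the continuity of entropy for $C^\infty$ surface diffeomorphisms, due to Katok~\cite{Katok}, Yomdin~\cite{Yomdin} and Newhouse~\cite{Newhouse}. We use the same two ingredients. Bounding the entropy at small scales by reparametrization, as in Lemma~\ref{lem:upper}, goes back to Yomdin and to Buzzi~\cite{Buzzi}. Quantitative versions appear in~\cite{Yomdin91,BLY,BN}. What Theorem~\ref{thm:main} adds is that both bounds can be enumerated from enclosures of the map, and that they converge to the same number.

Entropy is known to be uncomputable for cellular automata~\cite{HKC} and piecewise affine maps~\cite{Koiran}. The possible values have been characterized for multidimensional shifts of finite type~\cite{HM} and for several classes of computable continuous maps~\cite{GHRS}. Theorem~\ref{thm:three} is a smooth counterpart. Its use of a neutral direction follows the classical examples of discontinuous entropy~\cite{Misiurewicz}.

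Several parts of the proof of Theorem~\ref{thm:flow} are borrowed. Tapes were encoded in Cantor sets by Moore~\cite{Moore}. Hooper's theorem was applied to continuous state spaces in~\cite{BBKPT}, and the alternating registers are from~\cite{Branicky}. Polynomial differential equations are known to simulate Turing machines on unbounded domains~\cite{GCB}, and these simulations have been compactified~\cite{CMP}. There the memory moves towards a point at infinity, whereas our entropy estimate needs exact simulation at a fixed speed in a bounded region. The new ingredient that achieves this is the storage of stacks by monodromy. Recently, Lyapunov stability~\cite{Korda} and global asymptotic stability~\cite{SLL} of polynomial vector fields were shown to be undecidable. Those results concern yes-or-no properties of an equilibrium, while Theorem~\ref{thm:flow} excludes even a rough approximation of a numerical invariant.

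\section{Conclusion}\label{sec:concl}

For the topological entropy of $C^\infty$ diffeomorphisms, Milnor's question has a positive answer in dimension two and a negative answer in dimension three. The answer remains negative for polynomial vector fields with rational coefficients on a cube of dimension $11$.

We have not settled the case of polynomial \emph{maps} with rational coefficients in dimension three or more, since our exact memory relies on continuous time. We also have no useful bound on the running time of the algorithm, and our results say nothing about the measure-theoretic version of Milnor's question.

\end{document}
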